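\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,esint,enumitem}
\usepackage[margin=2.7cm]{geometry}
\setenumerate{label={\rm(\alph*)}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}
\newcommand{\B}{\mathbb B}
\newcommand{\Sp}{\mathbb S^{n-1}}
\newcommand{\HH}{\mathscr H}
\newcommand{\T}{\mathcal T}
\newcommand{\F}{\mathcal F}
\newcommand{\N}{\mathcal N}
\newcommand{\E}{\mathcal E}
\newcommand{\ee}{\mathfrak e}
\newcommand{\bb}{\mathfrak b}
\newcommand{\mm}{\mathsf m}
\newcommand{\ep}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\vr}{\varrho}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\dr}{\frac{\mathrm dr}{r}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\di}{div}
\DeclareMathOperator{\im}{im}
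\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\bv}{BV}

\begin{document}
\title{Endpoint trace inequalities and cancellation on subspaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 26D10; Secondary: 46E35, 28A75, 42B20}
\keywords{Canceling operators, weak cancellation, trace inequalities, linear $L^1$-estimates, Lebesgue points, singular integrals.}

\begin{abstract}
We characterize the elliptic operators $\B$ of order $k$ on $\R^n$ for which $\|\B u\|_{L^1}$ controls the integral of $|D^{k-j}u|$ against every measure of $(n-j)$-dimensional growth. The operator must be canceling on subspaces of dimension $j+1$ and uniformly weakly canceling on subspaces of dimension $j$. For $j=1$ this settles a problem of Gmeineder, Rai\c t\u a and Van Schaftingen for operators of every order. We also characterize the operators for which $D^{k-j}u$ is approximately continuous $\HH^{n-j}$-almost everywhere whenever $\B u$ is a measure.
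\end{abstract}
\maketitle

\section{Introduction}
Let $\B$ be a homogeneous elliptic operator of order $k$ on $\R^n$, from $V$ to $W$. Following the work of Bourgain and Brezis \cite{BB}, Van Schaftingen \cite{VS} proved that
\[
\|D^{k-j}u\|_{L^{n/(n-j)}}\le c\|\B u\|_{L^1}\quad\text{for }u\in C_c^\infty(\R^n,V)\qquad[1\le j\le\min\{k,n-1\}]
\]
exactly when $\B$ is \emph{canceling}. In the limiting case $j=n$, two conditions appear. Rai\c t\u a \cite{R} showed that $D^{k-n}u$ is bounded in terms of $\|\B u\|_{L^1}$ if and only if $\B$ is \emph{weakly canceling}. Rai\c t\u a and Skorobogatova \cite{RS} showed, for $k=n$, that all maps for which $\B u$ is a measure are continuous if and only if $\B$ is canceling.

These two results describe $D^{k-n}u$ on sets of dimension zero. We study $D^{k-j}u$ on sets of the critical dimension $n-j$, for every $j<n$. The $L^\infty$-estimate then becomes the \emph{endpoint trace inequality}
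\begin{equation}\label{eq:trace}
\int|D^{k-j}u|\dd\sigma\le c\,\sup_{x,r}\frac{\sigma(B(x,r))}{r^{n-j}}\,\|\B u\|_{L^1}\quad\text{for }u\in C_c^\infty(\R^n,V)\text{ and measures }\sigma\ge0 .
\end{equation}
For $\B=D^k$ it is classical and rests on the coarea formula \cite{MZ,Adams}. Gmeineder, Rai\c t\u a and Van Schaftingen \cite{GRVS} considered $j=1$. They showed that ellipticity and a \emph{strong cancellation} condition are necessary, proved the inequality on hyperplanes for $\mathbb C$-elliptic operators, and left the sufficiency of their conditions open.

We say that $\B$ is \emph{canceling on $i$-planes} if $\bigcap_{\xi\in H\setminus\{0\}}\im\B(\xi)=\{0\}$ for every subspace $H$ of dimension $i$. Cancellation is the case $i=n$ and strong cancellation is the case $i=2$. Write $\B^\dagger=(\B^*\B)^{-1}\B^*$. We say that $\B$ is \emph{uniformly weakly canceling on $j$-planes} if, with one constant for all $w\in W$ and all $H$ of dimension $j$,
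\begin{equation}\label{eq:UWC}
\Big|\int_{\Sp\cap H}\B^\dagger(\xi)w\otimes\xi^{\otimes(k-j)}\dd\HH^{j-1}(\xi)\Big|\le c\max_{\xi\in\Sp\cap H}\dist\big(w,\im\B(\xi)\big).
\end{equation}
For $j=n$ this is the condition of \cite{R}. For odd $j$ it always holds, since the integrand is odd. Let $\B_H$ be the operator on $H$ whose symbol is the restriction of that of $\B$.

\begin{theorem}\label{thm:main}
Let $\B$ be elliptic of order $k$ and $1\le j\le\min\{k,n-1\}$. The following are equivalent:
\begin{enumerate}
\item The inequality \eqref{eq:trace} holds.
\item $\B$ is canceling on $(j+1)$-planes, and $\|D^{k-j}v\|_{L^\infty(H)}\le c\|\B_Hv\|_{L^1(H)}$ for $v\in C_c^\infty(H,V)$, with one constant for all $H$ of dimension $j$.
\item $\B$ is canceling on $(j+1)$-planes and uniformly weakly canceling on $j$-planes.
\end{enumerate}
\end{theorem}

For $j=1$, ellipticity is necessary by \cite[Prop.~1.3]{GRVS}. Thus \emph{an arbitrary homogeneous operator satisfies \eqref{eq:trace} with $j=1$ if and only if it is elliptic and strongly canceling}. We do not treat non-elliptic operators when $j\ge2$.

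Two examples illustrate the conditions. The operator $\nabla\Delta$ annihilates all harmonic functions, so it is not $\mathbb C$-elliptic, but it satisfies \eqref{eq:trace} with $j=1$. The operator $(\curl\curl,\nabla\di)$ on $\R^3$ is elliptic and canceling, but it violates \eqref{eq:UWC} for $j=2$, so it has no endpoint trace inequality in dimension one.

Our second result extends the continuity theorem of \cite{RS} to all dimensions. As usual, $\bv^\B_{\rm loc}$ consists of the maps $u\in W^{k-1,1}_{\rm loc}$ for which $\B u$ is a locally finite measure.

\begin{theorem}\label{thm:fine}
Let $\B$ be elliptic of order $k$ and $1\le j\le\min\{k,n-1\}$.
\begin{enumerate}
\item If the conditions of Theorem~\ref{thm:main} hold and $u\in\bv^\B_{\rm loc}(\R^n)$, then the set of non-Lebesgue points of $D^{k-j}u$ is countably $\HH^{n-j}$-rectifiable.
\item This set is $\HH^{n-j}$-null for all $u\in\bv^\B_{\rm loc}(\R^n)$ if and only if $\B$ is canceling on $j$-planes.
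\end{enumerate}
\end{theorem}

For $j=1$ and $\mathbb C$-elliptic operators, capacitary bounds for this set are given in \cite{AS}.

Both theorems follow from an estimate for constrained measures. Put $\ell=n-j$. As in \cite{ADHR}, a homogeneous operator $\A$ acting on $W$-valued maps is \emph{$\ell$-cocanceling} if, for $w\ne0$, the polynomial $\A(\cdot)w$ vanishes identically on no subspace of dimension $j+1$. Let $K\in C^\infty(\R^n\setminus\{0\},W^*)$ be $(-\ell)$-homogeneous. We call $K$ \emph{weakly canceling} if, for all $w$ and all $\ell$-dimensional subspaces $\pi$,
\begin{equation}\label{eq:WC}
\Big|\int_{\Sp\cap\pi}Kw\dd\HH^{\ell-1}\Big|\le c\max_{\xi\in\Sp\cap\pi^\perp}|\A(\xi)w| .
\end{equation}
Fix $\psi\in C_c^\infty((0,1))$ with $\psi\ge0$ and $\int\psi(r)\dr=1$. Set $K_r(x)=\psi(|x|/r)K(x)$, so that $K=\int_0^\infty K_r\dr$.

\begin{theorem}\label{thm:kernel}
Let $1\le\ell\le n-1$, let $\A$ be $\ell$-cocanceling and let $K$ be weakly canceling. Suppose that $\sigma(B(x,r))\le r^\ell$ for all balls, and that $\A\mu=0$ in an open set $U\supset\spt\sigma+B(0,10nt)$. Then
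\[
\int\sup_{0<s<t}\Big|\int_s^tK_r*\mu\,\dr\Big|\dd\sigma\le c(\A,K)\,|\mu|(U).
\]
\end{theorem}

For $\A=\di$ and $\ell=1$, condition \eqref{eq:WC} reads $(K(x)+K(-x))x=0$. This is the endpoint of the trace inequalities for solenoidal measures in \cite{RSS}.

A general constraint has no coarea formula, and we use quantitative rectifiability in its place. The first step bounds the Jones square function of a positive measure by the amount by which it fails to solve the equation (Proposition~\ref{prop:jones}). The projection method of \cite{ADHR}, applied to $\mathbb C$-elliptic operators in \cite{AR}, requires more than $\ell$-cocancellation; for first-order constraints see also \cite{DGPR}. We combine instead a positive commutator identity with Serre's compensated integrability \cite{Serre}, in a dichotomy similar to that of Bourgain and Guth \cite{BG}, and with an excess decay argument in the manner of Allard \cite{Allard}. The second step bounds the truncated integrals on most of the mass of $\mu$ when its polar is almost constant. Here odd kernels are covered by \cite{GS}, and for even kernels we use coefficients modeled on those of Tolsa \cite{Talpha}. The last step is a stopping time argument in the spirit of \cite{DS}. The idea of paying for changes of the polar by increments of $L^1$-norms comes from \cite{ASW,St}.

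Section~\ref{sec:prel} contains notation and elementary lemmas. Section~\ref{sec:cocanc} proves the square function estimate. Theorem~\ref{thm:kernel} is proved in Section~\ref{sec:kernel}, and Theorems~\ref{thm:main} and \ref{thm:fine} in Section~\ref{sec:ell}.

\section{Preliminaries}\label{sec:prel}
\subsection{Basic notation}
Throughout, $1\le\ell\le n-1$ and $j=n-\ell$. The letter $\pi$ denotes an $\ell$-dimensional subspace or the orthogonal projection onto it, and $L$ an affine $\ell$-plane with direction $\vec L$. Balls are open. A cube $Q$ is half-open, with center $x_Q$ and side $r_Q$. We write $\phi_\kappa$ for a standard mollifier supported in $B(0,\kappa)$. Constants in $\lesssim$ and $O(\cdot)$, as well as $c$ and $C$, depend only on the dimensions, the operator and the kernel, unless stated otherwise. Further dependence is shown by subscripts.

We use three results from the literature. For a finite measure $\nu\ge0$ put
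\[
\theta(x,r)=\frac{\nu(B(x,r))}{r^\ell},\qquad b_L(x,r)=\frac1{r^{\ell+2}}\int_{B(x,r)}\dist(\cdot,L)^2\dd\nu,\qquad b=\min_Lb_L .
\]
\begin{itemize}
\item[(S)] \cite{Serre} If $A$ is a smooth, compactly supported field of positive semidefinite symmetric $h\times h$ matrices on $\R^h$, then $\|(\det A)^{1/h}\|_{L^{h/(h-1)}}\le c_h\|\di A\|_{L^1}$. This is trivial for $h=1$.
\item[(G)] \cite{GS} Let $K$ be odd. If $\theta\le M$ and $\int_B\int_0^{r(B)}b\theta\,\dr\dd\nu\le M\nu(B)$ for all balls $B$, then the singular integral with kernel $K$ is bounded on $L^2(\nu)$. By \cite[Ch.~2]{Tbook}, its maximal truncation then maps finite measures on $\R^n$ to $L^{1,\infty}(\nu)$, with norm at most $C_M$.
\item[(AT)] \cite{AT} If $0<\limsup_{r\to0}\theta(x,r)<\infty$ and $\int_0^1b(x,r)\dr<\infty$ for $\nu$-a.e.\ $x$, then $\nu\ll\HH^\ell$ and $\nu$ is carried by a countably $\ell$-rectifiable set.
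\end{itemize}

\subsection{Partial differential operators}
Operators are homogeneous with constant coefficients, and $\B$ is \emph{elliptic} if $\B(\xi)$ is injective for real $\xi\ne0$. In that case the operator with symbol
\[
\A(\xi)=\det\big(\B^*(\xi)\B(\xi)\big)\big(\mathrm{Id}-\B(\xi)\B^\dagger(\xi)\big)
\]
satisfies $\A\B=0$, and $|\A(\xi)w|\approx\dist(w,\im\B(\xi))$ on $\Sp$ \cite{VS}. For compactly supported $u$ we have $D^{k-j}u=K*\B u$. Here $K$ is smooth away from $0$ and $(-\ell)$-homogeneous, and $\widehat K(\xi)w=\mathrm i^{-j}\B^\dagger(\xi)w\otimes\xi^{\otimes(k-j)}$; see \cite[Lem.~2.1]{RS}.

\begin{lemma}\label{lem:dict}
If Theorem~\ref{thm:main}{\rm(c)} holds, then $\A$ is $\ell$-cocanceling and the components of $K$ are weakly canceling.
\end{lemma}
\begin{proof}
The first claim is the definition. Apply Parseval's formula to $K$ and the Gaussian $\exp(-|\pi x|^2/R^2-|\pi^\perp x|^2)$, and compare the coefficients of $\log R$ as $R\to\infty$. This gives $\int_{\Sp\cap\pi}K=c\int_{\Sp\cap\pi^\perp}\widehat K$, so \eqref{eq:UWC} implies \eqref{eq:WC}.
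\end{proof}

Until Section~\ref{sec:ell}, $\A$ is any $\ell$-cocanceling operator and $p$ is its order.

\subsection{Multiscale coefficients}
For a distribution $S$ let
\[
[S]_i(x,r)=r^{-\ell}\sup\big\{|S(\varphi)|\colon\varphi\in C_c^\infty(B(x,r)),\ |D^{i'}\varphi|\le r^{-i'}\text{ for }i'\le i\big\}.
\]
Let $N$ be a large integer, fixed in Lemma~\ref{lem:decay}. To a measure $\nu\ge0$ we associate
\[
d_\pi=\max_{v\in\pi,\,|v|=1}r[\partial_v\nu]_N,\qquad d=\min_\pi d_\pi,\qquad\tau=d+\sqrt{b\theta},\qquad e=\min_{|w|=1}r^p[\A(w\nu)]_{p+1}.
\]
Thus $d$ measures the failure of translation invariance, $\tau$ the failure of flatness, and $e$ the failure of the equation. All are $O(\theta)$, and $b\lesssim\tau$. We also set
\[
\mathrm d\omega=r^{-j}\dd x\,\dr,\qquad\T=\int\tau^2\dd\omega .
\]
If $\nu$ has a bounded density with compact support, then $\int\theta^2\dd\omega<\infty$, and so $\T<\infty$.

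Each of these coefficients $q$ satisfies $q(x,r)\le(r'/r)^Cq(x',r')$ when $B(x,r)\subset B(x',r')$. Hence the sum of $r^\ell q$ over balls of radius $r$ with bounded overlap is $O(r^{-j}\int q(x,2r)\dd x)$, and $\iint q\dd\nu\,\dr\lesssim\int q\theta\dd\omega$. The coefficients are unchanged if lengths are divided by $r$ and masses by $r^\ell$. We shall therefore prove estimates at scale $1$ and then \emph{integrate over positions and scales}.

\begin{lemma}\label{lem:tilt}
We have
\begin{equation}\label{eq:tilt}
|\pi-\pi'|\,\theta(x,r)\lesssim(d_\pi+d_{\pi'}+\tau)(x,2r).
\end{equation}
If $L$ is optimal for $b(x,2r)$, then $d_{\vec L}(x,r)\lesssim\tau(x,2r)$.
\end{lemma}
\begin{proof}
Let $r=1$, let $L$ be optimal, and let $y_i$ be normal coordinates to $L$. We may assume that $L$ meets $B(x,2)$. Let $\chi$ be a cut-off between $B(x,1)$ and $B(x,2)$. Integrating $\chi\,\partial_vy_i=\partial_v(\chi y_i)-y_i\partial_v\chi$ for $v\in\pi$ gives $|\pi-\vec L|\theta(x,1)\lesssim(d_\pi+\sqrt{b\theta})(x,2)$. Both claims follow, because $d_{\vec L}\le d_\pi+C|\pi-\vec L|\theta$.
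\end{proof}

\begin{lemma}\label{lem:flat}
Let $L$ be optimal for $b(x_0,16)$ and $0<\vt<1$. If $x\in B(x_0,2)$ and $\dist(x,L)\le\vt/2$, then $\theta(x_0,1)\le C\theta(x,\vt)+C_\vt\tau(x_0,16)$.
\end{lemma}
\begin{proof}
Take a smooth $\varphi$ with $1_{B(0,\vt/4)}\le\varphi\le1_{B(0,\vt/2)}$. By Lemma~\ref{lem:tilt}, $\varphi*\nu$ oscillates by at most $C_\vt\tau$ on $L\cap B(x_0,3)$. At the projection of $x$ it is at most $\nu(B(x,\vt))$. The part of $B(x_0,1)$ within $\vt/8$ of $L$ is covered by $C\vt^{-\ell}$ balls of radius $\vt/4$ centered on $L$. The rest has mass at most $C_\vt b$.
\end{proof}

\begin{lemma}\label{lem:drop}
For $\ep>0$ and $R\ge1$,
\[
\iint\big(\theta(x,Rr)-C_\ep R^\ep\theta(x,r)\big)^+\dd\nu(x)\dr\le C_\ep R^\ep\,\T .
\]
\end{lemma}
\begin{proof}
With $B=B(x_0,1)$ and the constants of Lemma~\ref{lem:flat}, we have
\[
\int_B\big(\nu(B)-2C\theta(x,\vt)\big)^+\dd\nu\le C'_\vt\tau(x_0,16)^2 .
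\]
This is clear if $2C_\vt\tau\ge\nu(B)$. Otherwise the integrand vanishes within $\vt/2$ of $L$, and we use $b\,\nu(B)\lesssim\tau^2$. Integrating over positions and scales, and renaming $\vt$, we obtain $\iint(\theta(x,r)-C_1\theta(x,\vt r))^+\dd\nu\dr\le C_\vt\T$ with $C_1$ independent of $\vt$. Fix $\vt$ with $C_1\le\vt^{-\ep}$ and iterate.
\end{proof}

We fix $3^n$ dyadic systems such that each ball $B(x,r)$ lies in a cube $Q(x,r)$ of one of them, whose side is comparable to $r$ and depends only on $r$. Let $\Delta_Q$ denote the martingale differences in $L^2(\nu)$.

\begin{lemma}\label{lem:haar}
Let $\mu=\lambda\nu$ with $|\lambda|\le1$, let $w_{x,r}=\fint_{Q(x,r)}\lambda\dd\nu$, and let $\lambda_0\in W$. Then
\[
[\mu-w_{x,r}\nu]_1(x,r)^2\le\theta(x,Cr)\,\Gamma(x,r),\qquad\text{where }\int\Gamma\dd\omega\lesssim\int|\lambda-\lambda_0|^2\dd\nu .
\]
\end{lemma}
\begin{proof}
On $Q=Q(x,r)$ we have $\lambda-w_{x,r}=\sum_{Q'\subset Q}\Delta_{Q'}\lambda$. A test function oscillates by $O(r_{Q'}/r_Q)$ on $Q'$. By the Cauchy--Schwarz inequality we may take $\Gamma=Cr^{-\ell}\sum_{Q'\subset Q}(r_{Q'}/r_Q)\|\Delta_{Q'}\lambda\|^2_{L^2(\nu)}$. The bound on its integral follows from orthogonality.
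\end{proof}

\section{Cocanceling operators}\label{sec:cocanc}
In this section $\nu\ge0$ has a bounded density with compact support.

\begin{proposition}\label{prop:jones}
We have $\T\lesssim\int e^2\dd\omega$.
\end{proposition}

For $|w|=1$ put $P(\xi)=|\A(\xi)w|^2$ and $m=2p$. These polynomials form a compact family, and none of them vanishes on a subspace of dimension $j+1$. If $w$ is optimal for $e(x,r)$, then $r^m[P(\partial)\nu]_{m+1}(x,r)\lesssim e(x,r)$.

\subsection{Spreading of energy}
Here $q$ denotes a unit cube and $Q$ a dyadic cube with $r_Q\ge1$. Let $f$ be a smooth vector-valued map, and let $F(q)\ge\max_{i\le m}\sup_{2q}|D^if|$. Put
\[
\F(Q)=\sum_{q\subset3Q}F(q)^2,\qquad\N_\ell(q)=\int_{2q}|f|^2,\qquad\N_{\ell+1}(q)=\min_\pi\int_{2q}|\nabla_\pi f|^2 .
\]

\begin{lemma}\label{lem:key}
Let $h\in\{\ell,\ell+1\}$ and $0<\ep<1$. There is $c=c_\ep\in(0,1)$ with the following property. Given $Q_0$ of side $R$, call $q$ \emph{spread in $Q$} if $q\subset Q\subset Q_0$, $r_Q\ge R^c$ and $F(q)^2\le r_Q^{\ep-h}\F(Q)$. Then the cubes $q\subset Q_0$ that are spread in no $Q$ satisfy
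\[
\sum\N_h(q)\le C_\ep R^{-c}\F(Q_0)+C_\ep R^2\int_{3Q_0}|P(\partial)f|^2 .
\]
\end{lemma}
\begin{proof}
Constants may depend on $\ep$. Write $\mathsf D=-\mathrm i\partial$, and let $\mathcal P$ be the Euclidean space of real polynomials of degree at most $m$. For a subspace $I\subset\mathcal P$ containing $P$, let $|If|^2=\sum_S|S(\mathsf D)f|^2$, where $S$ runs over an orthonormal basis of $I$. We prove the lemma with $|If|$ in place of $|P(\partial)f|$, by descending induction on $\dim I$. Since $\sum_{q\subset Q}\N_h(q)\lesssim\F(Q)$, we may assume that $R$ is large and
\begin{equation}\label{eq:small}
\int_{3Q_0}|If|^2\le R^{-2}\F(Q_0).
\end{equation}

\emph{Step 1: heavy cubes.} Fix $i_0$ with $2^{-i_0}\le\ep/4n$. Let $\rho_0=R$, and let $\rho_{i+1}$ be the least power of $2$ that is at least $\rho_i^{1/2}$. Let $Q\subset Q'\subset Q_0$ have sides $s=\rho_{i+1}$ and $\rho=\rho_i$, with $i<i_0$. Call $Q$ \emph{heavy} if $\F(Q)>(s/\rho)^{h-\ep/2}\F(Q')$. Then $Q'$ contains $O((\rho/s)^{h-\ep/2})$ heavy cubes of side $s$. If $q$ lies in no heavy cube, then
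\[
F(q)^2\le(\rho_{i_0}/R)^{h-\ep/2}\F(Q_0)\le R^{\ep-h}\F(Q_0),
\]
so $q$ is spread in $Q_0$. It remains to treat the heavy cubes, over which $\sum\F(Q)\lesssim\F(Q_0)$.

\emph{Step 2: an almost divergence-free tensor.} Write $S_a=\partial S/\partial\xi_a$ and
\[
T_{aa'}=\operatorname{Re}\sum_S\langle S_a(\mathsf D)f,S_{a'}(\mathsf D)f\rangle .
\]
This matrix is symmetric and positive semidefinite. The operators $S(\mathsf D)$ and $S_a(\mathsf D)$ are formally self-adjoint and commute. Hence, for a real test function $\varphi$,
\[
\int\langle S(\mathsf D)(\varphi f),S_a(\mathsf D)f\rangle=\int\langle S_a(\mathsf D)(\varphi f),S(\mathsf D)f\rangle .
\]
Expand the left side by the Leibniz rule, and view $F$ as a step function. We get
\[
\Big|\int T\nabla\varphi\Big|\lesssim\int\sum_{i\le m}|D^i\varphi|\,F|If|+\int\sum_{2\le i\le m}|D^i\varphi|\,F^2 .
\]
Let $\chi$ be a cut-off between $2Q'$ and $3Q'$, and let $T'=(\chi T)*\phi_{10ns}$. Since $s^2\ge\rho$, it follows that $\|\di T'\|_{L^1}\lesssim\int_{3Q'}(F|If|+\rho^{-1}F^2)$. By \eqref{eq:small}, the sum of these norms over all $Q'\subset Q_0$ of side $\rho$ is $O(\rho^{-1}\F(Q_0))$.

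Choose $h$ of the coordinates, and let $T''$ be the corresponding principal submatrix of $T'$. Apply (S) to the integral of $T''$ over the other coordinates. By H\"older's inequality and the concavity and homogeneity of $\det^{1/h}$,
\begin{equation}\label{eq:serre}
\int_{U\times\R^{n-h}}(\det T'')^{1/h}\lesssim|U|^{1/h}\|\di T'\|_{L^1}\qquad\text{for }U\subset\R^h .
\end{equation}
Let $\delta=R^{-2^{-i_0}\ep/8n}$. Call a heavy cube \emph{broad} if the $h$-th largest eigenvalue of $\int_{3Q}T$ exceeds $\delta^2\F(Q)$. On $Q$ we have $T'\gtrsim s^{-n}\int_{3Q}T$. So for a broad cube, $\int_Q(\det T'')^{1/h}\gtrsim\delta^2\F(Q)$ for some choice of coordinates. Let $U$ be the projection of the heavy cubes in $Q'$, so that $|U|^{1/h}\lesssim\rho(\rho/s)^{-\ep/2n}\lesssim\rho\delta^4$. Summing \eqref{eq:serre} gives
\[
\sum_{Q\text{ broad}}\F(Q)\lesssim\delta^2\F(Q_0).
\]
By \eqref{eq:small}, the same bound holds for the heavy cubes with $\int_{3Q}|If|^2>\delta^2\F(Q)$.

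\emph{Step 3: the other heavy cubes.} For each of them there is a subspace $H$ of dimension $n-h+1$ such that
\[
\int_{3Q}|If|^2+|(\partial_\eta S)(\mathsf D)f|^2\le2\delta^2\F(Q)\qquad\text{for unit vectors }S\in I,\ \eta\in H.
\]
Suppose first that one such $\partial_\eta S$ has distance at least $\delta^{1/2}$ from $I$. This cannot happen when $I=\mathcal P$, which starts the induction. Then $I'=I+\R\,\partial_\eta S$ satisfies $\int_{3Q}|I'f|^2\lesssim\delta\F(Q)$. Apply the inductive hypothesis, with exponent $c'$, to the subcubes of $Q$ of side comparable to $\delta^{-1/4}$. If $c$ is small, the cubes $q\subset Q$ that are not spread contribute $O((\delta^{c'/4}+\delta^{1/2})\F(Q))$.

Suppose next that all these distances are less than $\delta^{1/2}$. By iteration, every derivative $\partial_H^\beta P$ along $H$ is within $C\delta^{1/2}$ of $I$. Let $\mathsf W=\sum_\beta|\partial^\beta_HP|$, and let $g$ be $f$ times a cut-off between $2Q$ and $3Q$. Then $\int\mathsf W^2|\hat g|^2\lesssim\delta\F(Q)$.

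If $h=\ell$, then $\dim H=j+1$, and the terms with $|\beta|=m$ give $\mathsf W\gtrsim1$. Hence $\sum_{q\subset Q}\N_\ell(q)\lesssim\delta\F(Q)$.

If $h=\ell+1$, let $\pi=H^\perp$. For a unit vector $\xi\in\pi$, the polynomial $P$ does not vanish identically on $\xi+H$. So $\mathsf W(\xi)\gtrsim1$ by compactness. Homogeneity and Taylor's formula along $H$ give $|\pi\xi|^m\lesssim(1+|\xi|)^m\mathsf W(\xi)$ for all $\xi$. Thus $|\pi\xi|^2\lesssim(1+|\xi|)^2\mathsf W^{1/m}$, and by H\"older's inequality
\[
\sum_{q\subset Q}\N_{\ell+1}(q)\lesssim\Big(\int\mathsf W^2|\hat g|^2\Big)^{\frac1{2m}}\Big(\int(1+|\xi|)^4|\hat g|^2\Big)^{1-\frac1{2m}}\lesssim\delta^{\frac1{2m}}\F(Q).
\]
Since $\delta$ is a negative power of $R$, the lemma follows.
\end{proof}

\subsection{Approximate translation invariance}
Let $\kappa\le1/4$ be a power of $2$, let $f=\nu*\phi_\kappa$, and write $\N=\N_{\ell+1}$. Put
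\[
E_\rho(U)=\rho^{-\ell}\sum_{Q\subset U,\ r_Q=\rho}\nu(Q)^2,\qquad B_Q=B(x_Q,10nr_Q).
\]
When a cube $Q$ of side $R$ is under discussion, $\E$ denotes a term at most $C_{R,\kappa,\ep}\,e(4B_Q)^2$.

\begin{lemma}\label{lem:abs}
There is $c_0\in(0,1)$, independent of $\kappa$, such that for $Q$ of side $R$ and $\ep>0$,
\begin{align}
E_1(Q)&\le C_\ep R^{\ep-\ell}\nu(2Q)^2+\E,\label{eq:abs1}\\
\textstyle\sum_{q\subset Q}\N(q)&\le C_\kappa R^{-c_0-\ell}\nu(6Q)^2+\E.\label{eq:abs2}
\end{align}
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:key} with $h=\ell+1$, $\ep=1/2$ and $F(q)=C_\kappa\nu(3q)$. The cubes that are spread in a cube $Q'$ of side $\rho$ satisfy
\[
\sum F(q)^2\le\max F\cdot\sum F\le C_\kappa\rho^{-1/4}\big(\F(Q')+\rho^{-\ell}\nu(3Q')^2\big).
\]
Summing over $Q'$ and over dyadic $\rho\ge R^c$, we find $c_0$ with
\begin{equation}\label{eq:abs3}
\sum_{q\subset Q}\N(q)\le C_\kappa R^{-2c_0}\max_{1\le\rho\le R}E_\rho(5Q)+\E .
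\end{equation}
So \eqref{eq:abs2} follows from \eqref{eq:abs1}, rescaled, with $\ep=c_0$.

To prove \eqref{eq:abs1}, let $\pi$ be optimal for $\N(q)$, and let $\bar f$ be the average of the translates of $f$ by $\pi\cap B(0,1/4)$. On $\frac32q$ we have $\bar f\lesssim\kappa^{-j}\nu(3q)$, $\int\bar f\le\nu(3q)$ and $\int|f-\bar f|^2\le\N(q)$. Hence
\[
E_\kappa(q)\lesssim\kappa^j\int_{\frac32q}f^2\lesssim\nu(3q)^2+\N(q),
\]
uniformly in $\kappa$. Use \eqref{eq:abs3} on cubes of a side $R_0$ with $C_\kappa R_0^{-2c_0}\le1$. For $R\ge100R_0$ we get
\[
E_\kappa(Q)\le C\max_{1\le\rho\le R_0}E_\rho(\tfrac32Q)+\E .
\]
We now prove $E_\rho(Q)\le C_\ep(R/\rho)^\ep R^{-\ell}\nu(2Q)^2+\E$ by induction on $R/\rho$. By scaling we take $\rho=\kappa$. The case $R<100R_0$ is trivial if $C_\ep$ is large. Otherwise, split $\frac32Q$ into $6^n$ cubes of side $R/4$, whose doubles lie in $2Q$. The inductive hypothesis gives $E_\kappa(Q)\le C_2C_\ep R^{\ep-\ell}\nu(2Q)^2+\E$, with $C_2$ independent of $\kappa$. The induction closes if we chose $\kappa$ with $C_2\le\kappa^{-\ep}$.
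\end{proof}

The bound \eqref{eq:abs2} cannot be summed over all scales, since its right side does not vanish for flat measures. We correct this by applying Lemma~\ref{lem:key} to a tangential derivative.

\begin{lemma}\label{lem:rel}
For all $\kappa,\gamma>0$,
\[
\int\big((d(x,r)-\kappa\theta(x,4nr))^+\big)^2\dd\omega\le\gamma\T+C_{\kappa,\gamma}\int e^2\dd\omega .
\]
\end{lemma}
\begin{proof}
For $x\in q$ we have $d(x,1/2)\lesssim\N(q)^{1/2}+\kappa\nu(3q)$. Call $q$ \emph{bad} if $\N(q)>\kappa^2\nu(3q)^2$. After renaming $\kappa$, it suffices to bound the sum of $\N(q)$ over bad cubes, integrated over scales. From now on constants may depend on $\kappa$.

Write $\theta(Q)=\theta(B_Q)$ and $\tau(Q)=\tau(4B_Q)$, and let $\pi_Q$ be optimal for $d(4B_Q)$. Fix $Q_0$ of large side $R$ and put $\pi=\pi_{Q_0}$. Apply Lemma~\ref{lem:key} to $\nabla_\pi f$, with $h=\ell$, $\ep=c_0/4$ and $F(q)=C_\kappa d_\pi(B_q)$. Let $c$ be the resulting exponent.

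If $Q'$ is a child or a neighbor of $Q$, then $|\pi_{Q'}-\pi_Q|\theta(Q')\lesssim\tau(Q)+\tau(Q')$ by \eqref{eq:tilt}. By \eqref{eq:abs1}, $\sum_{q\subset Q'}\theta(q)^2\lesssim R^{c\ep/4}r_{Q'}^\ell\theta(Q')^2+\E$. Also $F(q)\lesssim\tau(q)+|\pi-\pi_q|\theta(q)$. Join $q$ to $Q_0$ through its ancestors and use the Cauchy--Schwarz inequality. This yields
\begin{equation}\label{eq:Fbound}
\F(Q_0)\lesssim R^{c\ep/2}\sum_{Q\subset3Q_0,\ 1\le r_Q\le R}r_Q^\ell\tau(Q)^2+\E .
\end{equation}
Note that $\N(q)\le\int_{2q}|\nabla_\pi f|^2\lesssim F(q)^2$. There are three kinds of bad cubes $q\subset Q_0$.

(i) Those that are not spread contribute at most $CR^{-c}\F(Q_0)+\E$.

(ii) Suppose that $q$ is spread in a cube $Q$ of side $\rho$ with $\F(Q)\ge\rho^{\ell-3\ep}\theta(Q)^2$. By \eqref{eq:abs2}, all unit cubes of $Q$ together contribute at most $C\rho^{-\ep}\F(Q)+\E$. The total is at most $CR^{-c\ep}\F(Q_0)+\E$.

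(iii) Suppose that $q$ is spread in a cube $Q$ of side $\rho$ with the opposite inequality. Then $\nu(3q)\lesssim F(q)\le\rho^{-\ep}\theta(Q)$. For $x\in\frac52q$ this gives $\theta(x,1/4)\lesssim\nu(3q)\lesssim\rho^{-\ep}\theta(x,20n\rho)$. So, for large $R$,
\[
\N(q)\lesssim\nu(3q)\nu(\tfrac52q)\lesssim\rho^{-\ep}\int_{\frac52q}\big(\theta(x,20n\rho)-C_{\ep/2}(80n\rho)^{\ep/2}\theta(x,\tfrac14)\big)^+\dd\nu .
\]

Now integrate over positions and scales. By \eqref{eq:Fbound}, the first two kinds give at most $CR^{-c\ep/2}(\log R)\T+C_R\int e^2\dd\omega$. By Lemma~\ref{lem:drop}, the third gives at most $C\sum_{\rho\ge R^c}\rho^{-\ep/2}\T$. It remains to take $R$ large.
\end{proof}

\subsection{Excess decay and monotonicity}
\begin{lemma}\label{lem:decay}
Let $M=\nu(B(x_0,1))>0$. Evaluate $b,\tau,e$ at $(x_0,16)$, and let $L$ be optimal for $b$. For $x\in B(x_0,1/2)$ and $\vt\le1/4$,
\[
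d(x,\vt)\le C\vt\tau\,1_{\{\dist(x,L)\le2\vt\}}+C_\vt(\tau^2/M+e).
\]
\end{lemma}
\begin{proof}
We have $b\lesssim\tau^2/M$ and $d(x,\vt)\le C_\vt\nu(B(x,\vt))$. So we may assume that $\dist(x,L)\le2\vt$ and $\tau+e\le cM$, with $c$ small. Use coordinates $(z,y)\in\R^\ell\times\R^j$ in which $L=\{y=0\}$ and $x$ lies on the $y$-axis. Let $\chi(y)$ be a cut-off between $|y|\le2$ and $|y|<3$. On $\{|z|<3\}$, let $a_0$ and $a_i$ be the projections onto $L$ of $\chi\nu$ and $y_i\chi\nu$. By Taylor's formula,
\begin{equation}\label{eq:dipole}
\nu=a_0\otimes\delta_0-\sum_{i=1}^ja_i\otimes\partial_i\delta_0+O(b)\qquad\text{on }\{|z|<3,\ |y|<2\},
\end{equation}
where the error is measured against $C^2$ test functions. For $i\ge1$ the mass of $a_i$ is $O(\tau)$. By Lemma~\ref{lem:tilt}, all $\nabla a_i$ are $O(\tau)$ against $C^N$ test functions.

Apply $P(\partial)$ to \eqref{eq:dipole}, with $w$ optimal for $e$, and read off the coefficients of the derivatives of $\delta_0$. We obtain a system $\mathsf M(\partial_z)(a_0,\dots,a_j)=O(b+e)$, against $C^{m+2}$ test functions. Here $\mathsf M(\zeta)$ sends $(t_0,t)\in\R\times\R^j$ to the polynomial $\eta\mapsto P(\zeta,\eta)(t_0-t\cdot\eta)$. It is injective for $\zeta\ne0$, because $P(\zeta,\cdot)\not\equiv0$.

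The maximal minors of $\mathsf M$ are therefore homogeneous polynomials without common nontrivial real zeros. The sum of their squares, multiplied by suitable powers of $|\zeta|^2$, is a homogeneous scalar symbol $\mathsf L$. It is elliptic, uniformly in $w$ and $L$. By Cramer's rule, $\mathsf L(\partial)a_i=O(b+e)$ against $C^{N_1}$ test functions, where $N_1=N_1(n,m)$. We fix $N=N_1+2$. Convolution with a fundamental solution and interior regularity give, on $|z|<5/2$,
\[
a_i=u_i+O(b+e),\qquad u_i\text{ smooth},\qquad|\nabla u_i|+|D^2u_i|\lesssim\tau+e,
\]
with the error again measured against $C^{N_1}$ test functions. Since $a_0(\{|z|\le2\})\ge M$, we have $u_0(0)\gtrsim M$.

Let $u=(u_1,\dots,u_j)$ and $S=Du(0)/u_0(0)$, so that $|S|\lesssim(\tau+e)/M$. Let $v\in\R^\ell$ be a unit vector and $\varphi$ a test function for $d(x,\vt)$. Then \eqref{eq:dipole} and integration by parts give
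\[
\int\partial_{(v,Sv)}\varphi\dd\nu=\int_L\big(-\varphi\,\partial_vu_0+\nabla_y\varphi\cdot(u_0Sv-\partial_vu)\big)\dd z+O_\vt(b+e+|S|\tau).
\]
For $|z|\le\vt$ we have $|u_0Sv-\partial_vu|\lesssim\vt(\tau+e)$. So the integral over $L$ is $O(\vt^\ell(\tau+e))$. This proves the claim, with the graph of $S$ as the plane.
\end{proof}

\begin{lemma}\label{lem:mono}
We have $\T\lesssim\int d^2\dd\omega$.
\end{lemma}
\begin{proof}
Let $\varphi$ be smooth, with $\varphi'<0$ on $[0,\frac12)$ and $\varphi=0$ on $[\frac12,\infty)$. Put $\Phi(z)=\varphi(|z|^2/2)$ and $\Psi(z)=\int_{|z|^2/2}^\infty\varphi$. Write $\langle g\rangle=\iint g\dd\nu(x)\dd\nu(y)$, $z=x-y$ and $\bar x=(x+y)/2$. The function $E(r)=r^{-\ell}\langle\Phi(z/r)\rangle$ tends to zero as $r\to0$ and as $r\to\infty$.

Let $\chi_a$ be a standard partition of unity subordinate to balls $B(x_a,\Lambda)$, with $\Lambda$ large. Let $\pi_a$ be optimal for $d_a=d(x_a,10\Lambda)$, and let $\Pi=\sum\chi_a\pi_a$. For every $\pi$ we have $-\ell\Phi-z\cdot\nabla\Phi=|\varphi'||\pi^\perp z|^2+\pi:D^2\Psi$. Therefore
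\begin{equation}\label{eq:mono}
E'(1)=\sum_a\big\langle\chi_a(\bar x)|\varphi'||\pi_a^\perp z|^2\big\rangle+\big\langle\Pi(\bar x):D^2\Psi(z)\big\rangle .
\end{equation}
For a ball $B$ of radius $1/4$, the quantity $b\theta$ is a constant multiple of $\min_\pi\iint_{B\times B}|\pi^\perp z|^2\dd\nu\dd\nu$. So the first term is at least $c\int(b\theta)(x,1/4)\dd x$, uniformly in $\Lambda$. For the second term, write
\[
\Pi(\bar x):D^2\Psi=\tfrac14(\di\di\Pi)(\bar x)\Psi-\sum_a\sum_v\partial_{x,v}\partial_{y,v}\big(\chi_a(\bar x)\Psi\big),
\]
where $v$ runs over an orthonormal basis of $\pi_a$. The double sum contributes at most $C_\Lambda\sum d_a^2$.

Let $U_{aa'}$ be the $1$-neighborhood of $\spt\chi_a\cap\spt\chi_{a'}$. By \eqref{eq:tilt},
\[
Z:=\sum_{a,a'}|\pi_a-\pi_{a'}|^2\int_{U_{aa'}}\theta(x,2)^2\dd x\le C_\Lambda\sum d_a^2+C\int(b\theta)(x,4)\dd x .
\]
We use the identities
\begin{gather*}
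\Pi-\Pi^2=\tfrac12\sum\chi_a\chi_{a'}(\pi_a-\pi_{a'})^2,\qquad\di\di\Pi^2=2\di(\Pi\di\Pi)+O(|\nabla\Pi|^2),\\
\Pi\di\Pi=\sum\chi_a\pi_a(\pi_{a'}-\pi_a)\nabla\chi_{a'} .
\end{gather*}
The terms $\di\di(\Pi-\Pi^2)$ and $|\nabla\Pi|^2$ contribute $O(\Lambda^{-2}Z)$. The summand $(a,a')$ of $\Pi\di\Pi$ takes values in $\pi_a$, and $\nabla_{\bar x}=\nabla_x+\nabla_y$. Its divergence therefore contributes at most $C_\Lambda d_a|\pi_a-\pi_{a'}|\nu(U_{aa'})$. These contributions add up to at most $C_\Lambda\sum d_a^2+\Lambda^{-2}Z$. Integrating \eqref{eq:mono} over scales, we arrive at
\[
0\ge(c-C\Lambda^{-2})\int b\theta\dd\omega-C_\Lambda\int d^2\dd\omega .
\]
Take $\Lambda$ large.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:jones}]
We use the notation of Lemma~\ref{lem:decay}, with $\vt\le1/8n$. If $\tau\le\eta M$, that lemma gives
\[
\vt^{-j}\int_{B(x_0,1/2)}d(x,\vt)^2\dd x\le(C\vt^2+C_\vt\eta^2)\tau^2+C_\vt e^2 .
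\]
If $\tau>\eta M$, then $d(x,\vt)\le(d(x,\vt)-\kappa\theta(x,4n\vt))^++C_\vt\kappa\tau/\eta$ on $B(x_0,1/2)$. Integrate over positions and scales, and apply Lemmas~\ref{lem:rel} and \ref{lem:mono}:
\[
\T\lesssim\big(\vt^2+C_\vt\eta^2+C_\vt\kappa^2\eta^{-2}+\gamma\big)\T+C_{\vt,\kappa,\gamma}\int e^2\dd\omega .
\]
Choose $\gamma$ and $\vt$ small, then $\eta$, then $\kappa$. Since $\T<\infty$, the first term can be absorbed.
\end{proof}

\section{Weakly canceling kernels}\label{sec:kernel}
Let $K$ be weakly canceling. For a $W$-valued measure $\mu$ put
\[
T_s\mu=\int_s^1K_r*\mu\,\dr\quad(0<s\le1),\qquad\ee=r^p[\A\mu]_{p+1}.
\]

\subsection{Singular integrals on almost flat measures}
\begin{proposition}\label{prop:sio}
Let $\nu$ have a bounded density with compact support, and let $|\mu|\le\nu$. Suppose that $\nu(\R^n)+\sup\theta+\T+\int\theta\ee\dd\omega\le M$. Then, for every $\gamma>0$,
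\[
\nu\big(\{\textstyle\sup_s|T_s\mu|>C_{M,\gamma}\}\big)\le\gamma .
\]
\end{proposition}
\begin{proof}
The odd and even parts of $K$ are both weakly canceling. If $K$ is odd, recall that $\iint b\dd\nu\dr\lesssim\T$. Restrict $\nu$ to the set where $\int_0^\infty b\,\dr\le CM/\gamma$ and apply (G).

Let $K$ be even. We bound $\sup_s|T_s\mu|$ in $L^1(\nu)$. Put $o=\min_{|w|\le1}[\mu-w\nu]_1$. Then $\int o^2\dd\omega\le C_M$ by Lemma~\ref{lem:haar}.

At scale $1$, let $\chi_a$ be a partition of unity subordinate to the balls $B_a=B(x_a,1)$, $x_a\in n^{-1}\mathbb Z^n$. Put $M_a=\nu(8B_a)$ and $\alpha_a=(\tau+o)(128B_a)$. Let $L_a$ and $w_a$ be optimal for $b$ and $o$ on $128B_a$. Write $\pi_a=\vec L_a$, and let $y_a(x)$ be $x$ minus its projection onto $L_a$. Balls with $M_a=0$ contribute nothing. Set
\[
\alpha_a(x)=\alpha_a+M_a|y_a(x)|,\qquad\bb_a=[y_a\otimes(\mu-w_a\nu)]_1(8B_a).
\]
At other scales these objects are defined by rescaling. Call a sum over $a$ \emph{admissible} if its integral over scales is at most $C_M$. The sums of $\alpha_a^2$ and of $M_a\ee(8B_a)$ are admissible, and
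\begin{equation}\label{eq:quad}
\int_{B_a}\frac{\alpha_a(x)^2}{M_a}\dd\nu\lesssim\alpha_a^2 .
\end{equation}

\emph{Step 1: the sum of $M_a\bb_a$ is admissible.} Let $\vt$ be small. Since $\bb_a\lesssim\alpha_a$, we have $M_a\bb_a\le C_\vt\alpha_a^2$ unless $\alpha_a\le c_\vt M_a$. In the latter case, split a test function for $\bb_a$ by the partition $\chi_{a'}$ at scale $\vt$. The pieces with $\dist(x_{a'},L_a)>2\vt$ contribute at most $C_\vt\alpha_a^2/M_a$.

For the other pieces, Lemma~\ref{lem:flat} gives $M_{a'}=\vt^{-\ell}\nu(8B_{a'})\gtrsim M_a$. Lemma~\ref{lem:tilt} then gives $|\pi_a-\pi_{a'}|\le C_\vt\alpha_a/M_a$. The $\nu$-means of $|y_a|$ and $|y_{a'}|$ over $8B_{a'}$ obey the same bound. Hence so does $y_a-y_{a'}$ in $C^1(8B_{a'})$. Testing with a cut-off gives the same bound for $|w_a-w_{a'}|$. Now use
\[
y_a(\mu-w_a\nu)=y_{a'}(\mu-w_{a'}\nu)+(y_a-y_{a'})(\mu-w_a\nu)+y_{a'}(w_{a'}-w_a)\nu .
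\]
It follows that $M_a\bb_a\le C\vt\sum_{a'}\vt^\ell M_{a'}\bb_{a'}+C_\vt\alpha_a^2$, where $B_{a'}$ runs over the balls meeting $8B_a$. Integrate over positions and scales. The left side is finite, since $\int\theta^2\dd\omega<\infty$. So the first term on the right can be absorbed.

\emph{Step 2: splitting the kernel.} Use coordinates $(z,y)\in\pi\times\pi^\perp$. Fix radial bump functions $\phi(z)\ge0$ and $\zeta(y)\ge0$ supported in the unit balls, with $\int\phi=1$, $\phi(0)>0$ and $\zeta=1$ near $0$. Expand $K_1=K^0(z)+\sum y_iK^i(z)+O(|y|^2)$, and put $g=\int K^0\dd z$ and $G^i=\int zK^i\dd z$. The function $K^0$ is even and the $K^i$ are odd. Bogovski\u\i's formula, with a radial weight, gives compactly supported solutions of
\[
\di U=K^0-g\phi,\qquad\di V^i=K^i+G^i\cdot\nabla\phi ,
\]
with $U$ odd and $V^i$ even. Moreover $\int V^i=-\int z\di V^i=0$. Let $\Xi_\pi=\zeta\,(U+\sum y_iV^i)$. This field is odd, is tangent to $\pi$, and depends smoothly on $\pi$. Both $\Xi_\pi$ and $\nabla\Xi_\pi$ have integral zero over $\pi$. We have
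\[
K_1=k_\pi+\di\Xi_\pi+O\big(|y|^21_{B(0,2)}\big),\qquad k_\pi=\zeta\Big(g\phi-\sum y_iG^i\cdot\nabla\phi\Big).
\]
Take $\pi=\pi_a$ and $x\in B_a$. The remainder, convolved with $\mu$, is $O(\alpha_a(x)^2/M_a)$ at $x$. We claim that
\begin{equation}\label{eq:main}
|k_\pi*\mu(x)|\lesssim\mathsf R:=\alpha_a(x)^2/M_a+\bb_a+\ee(8B_a).
\end{equation}
We may assume that $\alpha_a(x)\le cM_a$. Put $\bar w=(\zeta\phi)*\mu(x)$ and $\bar\theta=(\zeta\phi)*\nu(x)$. Then $\bar w=\bar\theta w_a+O(\alpha_a)$, and $\bar\theta\approx M_a$ by Lemma~\ref{lem:flat}. Let $S\colon\pi\to\pi^\perp$ have rows $S_i=-\bar\theta^{-1}(\zeta y_i\nabla\phi)*\nu(x)$. Then $|S|\lesssim\alpha_a(x)/M_a$, and by the definition of $\bb_a$,
\begin{equation}\label{eq:slope}
-(\zeta y_i\nabla\phi)*\mu(x)=S_i\otimes\bar w+O(\mathsf R).
\end{equation}
Consequently
\[
k_\pi*\mu(x)=\Big(g+\sum G^i\cdot S_i\Big)\bar w+O(\mathsf R)=\int_\pi K_1(z,Sz)\bar w\dd z+O(\mathsf R).
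\]
For a unit vector $\eta\in\pi^\perp$, let $\varphi=\zeta\phi\,(\eta\cdot y)^p/p!$. Then
\[
\A(\partial)\varphi=\zeta\phi\,\A(\eta)+\zeta\,(\eta\cdot y)\,D\A(\eta)[\nabla\phi]+O(|y|^2).
\]
Convolve with $\mu$ and use \eqref{eq:slope}. This gives $\A(\eta-S^*\eta)\bar w=O(\mathsf R)$. The vectors $\eta-S^*\eta$, $\eta\in\pi^\perp$, form the orthogonal complement of the graph of $S$. So \eqref{eq:WC}, applied to that graph, proves \eqref{eq:main}.

\emph{Step 3: the divergence term.} If $\varphi\in C_c^\infty(B(0,2))$ has integral zero over $\pi_a$, then $\varphi$ is a divergence along $\pi_a$ plus $O(|y|)$. By Lemma~\ref{lem:tilt} we obtain
\begin{equation}\label{eq:zero}
|\varphi*\mu(x)|\lesssim\|\varphi\|_{C^{N+2}}\,\alpha_a(x)\qquad\text{for }x\in4B_a .
\end{equation}
Put $X_a=\Xi_{\pi_a}*\mu$. Since $\sum\nabla\chi_a=0$,
\[
\sum_a\chi_a\di X_a=\sum_a\di(\chi_aX_a)-\sum_{a,a'}\chi_{a'}\nabla\chi_a\cdot(X_a-X_{a'}).
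\]
The kernel $\Xi_{\pi_a}-\Xi_{\pi_{a'}}$ is odd. Hence $|X_a-X_{a'}|\lesssim|\pi_a-\pi_{a'}|\alpha_a(x)$ on $B_a$, by \eqref{eq:zero}. For neighboring balls, $|\pi_a-\pi_{a'}|M_a\lesssim\alpha_a+\alpha_{a'}$ by Lemma~\ref{lem:tilt}. So the $L^1(\nu)$-norm of the double sum is admissible.

If $\dist(x_a,L_a)\le2$, let $\tilde X_a(x)=X_a(x-y_a(x))$. Otherwise let $\tilde X_a=0$. Put $h_a=\di(\chi_a\tilde X_a)$. By \eqref{eq:zero}, $X_a$ and $\nabla X_a$ are $O(\alpha_a)$ on $L_a\cap4B_a$, together with their tangential derivatives of any fixed order. Taylor's formula gives $\di(\chi_aX_a)=h_a+O(\alpha_a(x)^2/M_a)$. Since $\tilde X_a$ is tangent to $\pi_a$, we also have
\[
\|h_a\|_{C^1}\lesssim\alpha_a,\qquad\Big|\int h_a\dd\nu\Big|\lesssim\alpha_a^2 .
\]
By \eqref{eq:quad}, \eqref{eq:main} and Step~1, the $L^1(\nu)$-norm of $K_1*\mu-\sum h_a$ is admissible.

\emph{Step 4: summing over scales.} Assign the function $h_a$ at scale $r$ to the cube $Q(x_a,r)$. Let $h_Q$ be the integral in $\mathrm dr/r$ of the sum of the functions assigned to $Q$, and let $c_Q$ be the same integral of the numbers $\alpha_a$. Then
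\[
\sum_Q\Big|\int h_Q\dd\nu\Big|+\sum_Qc_Q^2\nu(Q)\le C_M .
\]
The first sum controls the means of the $h_Q$ in $L^1(\nu)$. For each dyadic system and each $i\ge0$, the functions $\Delta_{Q'}h_Q$ with $Q'\subset Q$ and $r_{Q'}=2^{-i}r_Q$ are martingale differences bounded by $C2^{-i}c_Q$. Apply Doob's inequality and sum in $i$. This bounds the remaining part of the maximal function in $L^2(\nu)$, apart from one incomplete generation. That generation is bounded by $C(\sum c_Q^21_Q)^{1/2}$.
\end{proof}

\subsection{Measures with almost constant polar}
\begin{proposition}\label{prop:good}
For each $\gamma>0$ there is $\eta>0$ with the following property. Let $\mu=\lambda\nu$ have compact support, where $\nu=|\mu|$ has mass at most $1$. Let $\vr_0$ be $1$-Lipschitz with $\inf\vr_0>0$. Suppose that, for some unit vector $\lambda_0$,
\[
\int|\lambda-\lambda_0|^2\dd\nu\le\eta,\qquad\int_{\{\vr_0(x)\le r\le t\}}\ee\dd\omega\le\eta+t\quad\text{for }0<t\le1 .
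\]
Then there is a set $G$ with $\nu(\R^n\setminus G)\le\gamma$ such that
\[
\theta(x,s)+|T_s\mu(x)|+\int_s^1b(x,r)\dr\le C_\gamma\qquad\text{for }x\in G,\ \vr_0(x)\le s\le1 .
\]
\end{proposition}
\begin{proof}
We choose $\kappa$ small, then $M$ large, and set $\eta=M^{-1/(\ell+1)}$.

\emph{Step 1: stopping.} Let $G_0$ be the set where the $3^n$ dyadic maximal functions of $|\lambda-\lambda_0|$ are at most $1/2$. Then $\nu(\R^n\setminus G_0)\lesssim\eta$, and we may assume that $G_0\ne\emptyset$. Call $B(z,r)$ a \emph{stopping ball} if $z\in G_0$, $r\ge\vr_0(z)$ and $\theta(z,r)>M$. Define the $1$-Lipschitz function
\[
\vr(x)=\max\Big\{\vr_0(x),\ \dist(x,G_0),\ \sup_{B(z,r)\text{ stopping}}(2r-|x-z|)\Big\}.
\]
If $r>\vr(x)$, there is $z\in G_0\cap B(x,r)$, and $B(z,2r)$ is not a stopping ball. Hence $\theta(x,r)\lesssim M$ and $|w_{x,r}|\ge1/2$. In particular $e\lesssim[\mu-w_{x,r}\nu]_1+\ee$. Use Lemma~\ref{lem:haar} and $\ee^2\lesssim M\ee$ for $r\le\eta$, and $e\lesssim\theta$ for $r>\eta$. This gives
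\begin{equation}\label{eq:err}
\int_{\{r>\vr\}}e^2\dd\omega\lesssim M\eta+\eta^{-\ell}\lesssim M\eta .
\end{equation}
Let $\nu'=\int\phi_{\kappa\vr(y)}(\cdot-y)\dd\nu(y)$, and define $\mu'$ in the same way. Primes will refer to these measures. The density of $\nu'$ is $O(\kappa^{-n}\vr^{-j}M)$, and $\theta'\le C_\kappa M$. Put
\[
X=\iint_{\{\kappa\vr(y)\le r\le8\vr(y)\}}\theta'(y,r)\,\dr\dd\nu'(y)<\infty .
\]

\emph{Step 2: the error of mollification.} For $r>\vr(x)/12$,
\[
\Delta:=[\nu-\nu']_1+[\mu-\mu']_1\lesssim\kappa r^{-\ell-1}\int_{B(x,3r)}\vr\dd\nu\lesssim\kappa M .
\]
Here $\vr\lesssim r$ on $B(x,3r)$, so Fubini's theorem gives $\int_{\{r>\vr/12\}}\Delta\dd\omega\lesssim\kappa$. Since $e'\lesssim e(x,12r)+\Delta$, this region contributes $O(M\eta+\kappa^2M)$ to $\int e'^2\dd\omega$.

For $r\le\vr(x)/12$, put $h=\kappa\vr(x)$ and $t=r+h$, and compare $\nu'$ with $\nu*\phi_h$ in $B(x,r)$. Only points $y\in B(x,2t)$ contribute, and they satisfy $|\kappa\vr(y)-h|\le2\kappa t$. For a test function $\varphi$ on $B(x,r)$ it follows that $|\varphi*\phi_{\kappa\vr(y)}-\varphi*\phi_h|\lesssim\kappa(r/t)^n$. Also $|D^i(\varphi*\phi_h)|\lesssim r^nh^{-n-i}$. Therefore
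\[
e'(x,r)\le C_\kappa(r/\vr(x))^je(x,2\vr(x))+C\kappa(r/t)^j\theta(x,2t).
\]
Square and integrate. The first term gives $C_\kappa M\eta$, by \eqref{eq:err}. The second gives at most
\[
C\kappa^2\int_{\{\kappa\vr\le r\le\vr/12\}}\theta(x,4r)^2\dd\omega\lesssim\kappa^2\int_{\{\kappa\vr\le r\le\vr/12\}}\theta'(x,6r)^2\dd\omega\lesssim\kappa^2X .
\]
Proposition~\ref{prop:jones} now yields $\T'\le C_\kappa M\eta+C\kappa^2(M+X)$.

For $r\le8\vr(y)$, the density bound gives $\theta'(y,\kappa^{n+1}r)\lesssim\kappa M$. Lemma~\ref{lem:drop}, with $R=\kappa^{-n-1}$ and $R^\ep=\kappa^{-1/2}$, gives $X\lesssim\kappa^{-1/2}\T'+\kappa^{1/3}M$. For small $\kappa$ we conclude that
\begin{equation}\label{eq:X}
X\le(C\kappa^{1/3}+C_\kappa\eta)M,\qquad\T'\le C_\kappa M .
\end{equation}

\emph{Step 3: the stopping balls have small mass.} Call a stopping ball $B=B(z,r)$ \emph{dominant} if $\vr(z)\le8r$. If it is not, there is a stopping ball $B'$ of radius greater than $4r$ with $4B\subset4B'$. The radii are bounded, so this process ends at a dominant ball. By Vitali's lemma there are disjoint dominant balls $B_i$, of radii $r_i$, such that the balls $20B_i$ cover $\Omega=\bigcup_{B\text{ stopping}}2B$.

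We have $\nu(20B_i)\lesssim Mr_i^\ell\le\nu(B_i)$, and $r_i\le\vr\le9r_i$ on $B_i$. If $x\in B_i$ and $|y-x|<\kappa\vr(x)$, then $\theta'(y,r)\gtrsim M$ for $4\vr(y)\le r\le8\vr(y)$. Hence $M\nu(\Omega)\lesssim X$. By \eqref{eq:X} we can fix $\kappa$ and $M$ so that the complement of $G_1=G_0\setminus\Omega$ has mass at most $\gamma/2$. On $G_1$ we have $\vr=\vr_0$.

\emph{Step 4: conclusion.} Constants may now depend on $\gamma$. For $r>\vr(x)/12$ we have $\ee'\lesssim\ee(x,12r)+\Delta$. For smaller $r$ we have $\ee'\lesssim\theta'\lesssim(r/\vr)^j$, and for $r\ge1/12$ we have $\ee'\lesssim r^{-\ell}$. Thus $\int\theta'\ee'\dd\omega\lesssim1$. By Proposition~\ref{prop:sio} and Chebyshev's inequality,
\[
\sup_s|T_s\mu'(x)|+\int_0^\infty b'(x,r)\dr+\int_{\vr(x)/2}^\infty\Delta(x,r)\dr\lesssim1
\]
on a set $G'$ with $\nu'(\R^n\setminus G')\le\gamma/2$. Let $G$ consist of the points $y\in G_1$ for which $B(y,\kappa\vr(y))$ contains a point $x\in G'$. Then $\nu(\R^n\setminus G)\le\gamma$. For such $x,y$ and $r\ge\vr(y)$ we have $\theta(y,r)\lesssim1$ and
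\[
|K_r*\mu(y)-K_r*\mu'(x)|\lesssim\vr(y)/r+\Delta(x,r),\qquad b(y,r)\lesssim(b'+\Delta)(x,4r).
\]
Integration in $r$ completes the proof.
\end{proof}

\subsection{General measures}
\begin{proof}[Proof of Theorem~\ref{thm:kernel}]
We may assume that $t=1$, that $\sigma$ has compact support, and that $\mu=0$ outside $U$. It suffices to treat the supremum over $s\ge s_0$, with a bound independent of $s_0>0$.

\emph{Step 1: increments of mass.} We use dyadic cubes of side at most $1$. Let $\mm(Q)$ be the sum of $|\mu(Q')|$ over the cubes $Q'\subset9Q$ of side $r_Q$. Put
\[
J_0(Q)=\mm(Q)-|\mu(9Q)|,\qquad J_1(Q)=\sum_{Q'\text{ child of }Q}|\mu(Q')|-|\mu(Q)|,\qquad J=J_0+J_1 .
\]
By telescoping, $\sum J_1\le|\mu|(U)$. The defect $J_0$ can only increase if $9Q$ is enlarged to a block of $16^n$ cubes. Let $u_r=r^{-n}1_{[0,r)^n}$. The mean of $\sum_{r_Q=r}J_0(Q)$ over translations of the grid is then at most $16^n(\|\mu*u_r\|_{L^1}-\|\mu*u_{16r}\|_{L^1})$. This also telescopes, so we can fix a grid with $\sum J\lesssim|\mu|(U)$. Put
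\[
J^*(Q)=\sum_{Q'\subset9Q,\ r_{Q'}\le r_Q}\frac{r_{Q'}}{r_Q}J(Q'),\qquad J^{**}=(J^*)^* .
\]
Then $\sum J^{**}\lesssim|\mu|(U)$. Expanding a Lipschitz function $\varphi$ along the dyadic generations, we get
\begin{equation}\label{eq:discr}
\Big|\int_Q\varphi\dd\mu-\varphi(x_Q)\mu(Q)\Big|\lesssim\operatorname{Lip}(\varphi)\,r_Q\hat\mm(Q),\qquad\hat\mm(Q)=|\mu(Q)|+\sum_{Q'\subset Q}\frac{r_{Q'}}{r_Q}J_1(Q').
\end{equation}
Let $\Phi(R)=\int_R\sup_{s_0\le s\le r_R}|\int_s^{r_R}K_r*\mu\,\dr|\dd\sigma$, with $\Phi(R)=0$ if $r_R\le s_0$.

We claim that each cube $R$ that meets $\spt\sigma$ and has $r_R>s_0$ admits a finite partition $\mathcal L$ into proper subcubes such that
\begin{equation}\label{eq:rec}
\Phi(R)\le C(\mm(R)+\Sigma_R)+\sum_{Q\in\mathcal L}\Phi(Q),\qquad\sum_{Q\in\mathcal L,\ r_Q>s_0}\mm(Q)\le\tfrac12\mm(R)+C\Sigma_R .
\end{equation}
Here $\Sigma_R$ is the sum of $J^{**}$ over the cubes in $R$ that contain a member of $\mathcal L$. Iterate the claim, starting from the unit cubes. Each cube occurs in at most two of the sums $\Sigma_R$. By the second inequality, the sum of $\mm(R)$ over all the cubes $R$ so obtained is $O(|\mu|(U))$. The first inequality then proves the theorem.

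To prove the claim, rescale so that $r_R=1$. We choose small constants $\gamma$, $\kappa$ and $\eta$, in this order. If $J^{**}(R)\ge\eta\mm(R)$, let $\mathcal L$ consist of the children of $R$. Then \eqref{eq:rec} follows from \eqref{eq:discr}. So assume that $J^{**}(R)<\eta\mm(R)$, and normalize $\mm(R)=1$.

\emph{Step 2: discretization.} Let $\mathcal S$ consist of the unit cubes in $9R$ and of their subcubes $Q$ with $r_Q\ge s_0$ and
\begin{equation}\label{eq:path}
\sum_{Q'\supset Q,\ r_{Q'}\le1}\frac{J^*(Q')}{|\mu(Q')|}\le\eta .
\end{equation}
A term with zero denominator counts as infinite. Put $\vr_0(x)=\min_{Q\in\mathcal S}(\dist(x,Q)+r_Q)$. Let $\mathcal W$ be the family of maximal cubes $q\subset9R$ with $r_q\le\kappa\inf_q\vr_0$. On each of them $r_q\approx\kappa\vr_0$. Set $\tilde\mu=\sum_{\mathcal W}\mu(q)\delta_{x_q}$.

Every $Q\in\mathcal S$ is a union of cubes of $\mathcal W$, so $|\mu(Q)|\le|\tilde\mu|(Q)$. By \eqref{eq:path}, $\sum_{\mathcal S}J^*\le\eta(1+\|\tilde\mu\|)$. A cube $Q'$ of side at most $1$ that contains some $q\in\mathcal W$ lies in $9Q$ for some $Q\in\mathcal S$ with $r_{Q'}\le r_Q\le C_\kappa r_{Q'}$. Indeed, one can take a suitable ancestor of the cube that realizes $\vr_0(x_q)$. It follows that
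\[
\|\tilde\mu\|\le\sum_{\mathcal W}\hat\mm(q)\le1+C_\kappa\sum_{\mathcal S}J^*,\qquad\text{and hence}\qquad\sum_{\mathcal W}\hat\mm(q)\le1+C_\kappa\eta\le2 .
\]
Moreover $|\tilde\mu(\R^n)|=1-J_0(R)\ge1-\eta$. So the polar $\lambda$ of $\tilde\mu$ satisfies $\int|\lambda-\lambda_0|^2\dd|\tilde\mu|\le C_\kappa\eta$, where $\lambda_0$ is the direction of $\tilde\mu(\R^n)$.

Let $\chi$ be a cut-off between $5R$ and $7R$, and let $\mu_0=\chi\tilde\mu$. Put
\[
\Delta(x,r)=r^{-\ell-1}\sum_{q\in\mathcal W,\ q\cap B(x,r)\ne\emptyset}r_q\hat\mm(q).
\]
For $r\le1$, \eqref{eq:discr} gives $[\chi\mu-\mu_0]_1\lesssim\Delta$. Since $\A\mu=0$ in $9R$, it also gives $r^p[\A\mu_0]_{p+1}\lesssim\Delta+r^{1-\ell}|\tilde\mu|(B(x,r))$. If $r\gtrsim\vr_0(x)$, the cubes in the sum have $r_q\lesssim\kappa r$. So the integrals of $\Delta$ over this region, against $\mathrm d\omega$ and against $\mathrm d\sigma\,\mathrm dr/r$, are $O(\kappa)$.

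Therefore Proposition~\ref{prop:good} applies to a fixed multiple of $\mu_0$. We obtain a set $G$ of centers $x_q$ with $|\mu_0|(\R^n\setminus G)\lesssim\gamma$.

\emph{Step 3: the partition.} Put $\vr_1(y)=\min\{1,\min_{x\in G}(|y-x|+\vr_0(x))\}$, so that $\vr_1\ge\vr_0$ on $9R$. Let $\mathcal L$ consist of the maximal cubes $Q\subset R$ with $100n\,r_Q\le\inf_Q\vr_1$. The cubes $9Q$ lie in $3R$ and have bounded overlap. On each of them $r_Q<\vr_1\lesssim r_Q$.

Let $y\in Q\in\mathcal L$ and $r_Q\le s\le1$. We show that $|T_s\mu_0(y)|\le C_\gamma$. This is clear if $\vr_1(y)=1$. Otherwise let $x\in G$ realize $\vr_1(y)$. For $r\ge r_Q$, the density bound at $x$ gives
\[
|K_r*\mu_0(y)|\le C_\gamma,\qquad|K_r*\mu_0(y)-K_r*\mu_0(x)|\le C_\gamma r_Q/r .
\]
The bound at $y$ thus follows from the one at $x$. Replacing $\mu_0$ by $\mu$ costs $O(\kappa)$ in $L^1(\sigma)$, and $\sigma(R)\lesssim1$. This proves the first inequality in \eqref{eq:rec}.

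Let $\mathcal W'$ consist of the $q\in\mathcal W$ with $x_q\in G$ that lie in $9Q$ for some $Q\in\mathcal L$ with $r_Q>s_0$. By bounded overlap, and since $\kappa$ is small,
\[
\sum_{Q\in\mathcal L,\ r_Q>s_0}\mm(Q)\le C\gamma+C\sum_{\mathcal W'}|\mu(q)| .
\]
Fix $\gamma$ with $C\gamma\le1/2$. For $q$ and $Q$ as above, $\vr_0(x_q)=\vr_1(x_q)>r_Q$. So $r_q\approx\kappa r_Q$, and the ancestor of $q$ of side $r_Q$ is not in $\mathcal S$. As $r_Q>s_0$, it violates \eqref{eq:path}.

Let $\mathcal V$ be the family of cubes of side at most $1$ that contain a member of $\mathcal W'$. Each lies in $9Q''$ for a cube $Q''$ that occurs in $\Sigma_R$ and is at most $C_\kappa$ times larger. Hence $\sum_{\mathcal V}J^*\le C_\kappa\Sigma_R$. For $Q'\in\mathcal V$ we have
\[
\mathsf p(Q'):=\sum_{q\in\mathcal W',\ q\subset Q'}|\mu(q)|\le|\mu(Q')|+\sum_{Q''\in\mathcal V,\ Q''\subset Q'}J_1(Q'').
\]
So the maximal cubes $Q'\in\mathcal V$ with $\mathsf p(Q')>2|\mu(Q')|$ satisfy $\sum\mathsf p(Q')\le2\sum_{\mathcal V}J^*$. For the $q\in\mathcal W'$ outside these cubes, the failure of \eqref{eq:path} gives
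\[
\eta\sum|\mu(q)|\le\sum_{Q'\in\mathcal V,\ 0<\mathsf p(Q')\le2|\mu(Q')|}\frac{J^*(Q')}{|\mu(Q')|}\,\mathsf p(Q')\le2\sum_{\mathcal V}J^* .
\]
This proves the second inequality in \eqref{eq:rec}.
\end{proof}

\section{Elliptic operators}\label{sec:ell}
We begin with necessity.

\begin{proposition}\label{prop:nec}
In Theorem~\ref{thm:main}, {\rm(a)} implies {\rm(b)}, and {\rm(b)} implies {\rm(c)}.
\end{proposition}
\begin{proof}
Let $H$ be a subspace and $w\in W$. Let $\chi\in C_c^\infty(H)$ be radial and equal to $1$ near $0$. Define Schwartz maps $v_\ep$ on $H$ by
\[
\hat v_\ep(\xi)=\mathrm i^{-k}\big(\chi(\ep\xi)-\chi(\xi/\ep)\big)\B^\dagger(\xi)w .
\]
Since $\A(\cdot)w$ is a polynomial, all smooth norms of $(\mathrm{Id}-\B\B^\dagger)w$ on $\Sp\cap H$ are controlled by its maximum there. A dyadic decomposition in $\xi$ therefore gives, uniformly in $H$,
\begin{equation}\label{eq:test}
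\|\B_Hv_\ep\|_{L^1}\lesssim|w|+\log(1/\ep)\max_{\xi\in\Sp\cap H}\dist(w,\im\B(\xi)).
\end{equation}

Assume (a). Write $x=(x',x'')\in H\times H^\perp$, and test \eqref{eq:trace} with $v(x')\varphi(x''/R)$, where $\varphi$ is a bump function. Let $\sigma$ be the product of a measure $\sigma_0$ on $H$ with Lebesgue measure on $H^\perp$, and let $R\to\infty$. We get $\int|D^{k-j}v|\dd\sigma_0\lesssim\|\B_Hv\|_{L^1}$ in two cases. In the first, $\dim H=j$ and $\sigma_0$ is a Dirac mass; this is the uniform $L^\infty$-estimate. In the second, $\dim H=j+1$ and $\sigma_0$ is length on a line.

Suppose that $\dim H=j+1$ and $0\ne w\in\im\B(\xi)$ for all $\xi\in H\setminus\{0\}$. Then $\|\B_Hv_\ep\|_{L^1}$ is bounded, by \eqref{eq:test}. Away from $0$, $D^{k-j}v_\ep$ converges to a nonzero $(-1)$-homogeneous map. This map is not integrable on some line, which contradicts Fatou's lemma. Hence (b) holds.

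If $\dim H=j$, then $|D^{k-j}v_\ep(0)|$ equals $c\log(1/\ep)$ times the left side of \eqref{eq:UWC}. So (b) and \eqref{eq:test} give \eqref{eq:UWC} as $\ep\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
It remains to prove that (c) implies (a). By Lemma~\ref{lem:dict}, Theorem~\ref{thm:kernel} applies to $\mu=\B u$. Let $s\to0$ and $t\to\infty$, and use Fatou's lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fine}]
(a) We may assume that $u$ has compact support. Put $\mu=\B u$, $\nu=|\mu|$ and $\Theta=\{x\colon\limsup_{r\to0}\theta(x,r)>0\}$. We have
\[
\fint_{B(x,s)}\Big|K*\mu-\int_s^\infty K_r*\mu(x)\dr\Big|\lesssim\theta(x,2s)+\int_s^\infty\frac sr\,\theta(x,2r)\dr .
\]
So a point $x\notin\Theta$ is a Lebesgue point of $D^{k-j}u$ if $T_s\mu(x)$ converges as $s\to0$.

Suppose that convergence fails on a subset of $\R^n\setminus\Theta$ of positive $\HH^\ell$-measure. This Borel set contains a compact set $F$ with $0<\HH^\ell(F)<\infty$, which carries a measure $\sigma\ne0$ with $\sigma(B(x,r))\le r^\ell$ \cite[Ch.~8]{Mattila}. Since $F\cap\Theta=\emptyset$, we have $\nu(F)=0$ \cite[Thm.~6.9]{Mattila}. Apply Theorem~\ref{thm:kernel} with $U=F+B(0,10nt)$ and let $t\to0$. It shows that $T_s\mu$ converges $\sigma$-almost everywhere, a contradiction.

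It remains to see that $\Theta$ is rectifiable. Let $Z$ be the set where $\sup_r\theta(x,r)+\int_0^1b(x,r)\dr=\infty$, and suppose that $\nu(Z)>0$. Choose a $\nu$-density point $x$ of $Z$ that is a Lebesgue point of the polar, and small radii $r$ with $\nu(B(x,2r))\lesssim\nu(B(x,r))$. Rescale $B(x,r)$ to the unit ball, multiply $\mu$ by a cut-off, and normalize its mass. The result satisfies the assumptions of Proposition~\ref{prop:good} for every constant function $\vr_0>0$. Letting this constant tend to zero, we get $\nu(Z\cap B(x,r))\lesssim\gamma\,\nu(B(x,r))$. For small $\gamma$ this is a contradiction.

Thus $\nu(Z)=0$, and (AT) applies to the restriction of $\nu$ to $\Theta$. On $\Theta$ we also have $\HH^\ell\ll\nu$, by \cite[Thm.~6.9]{Mattila}. Hence $\Theta$ is countably $\HH^\ell$-rectifiable.

(b) Let $\B$ be canceling on $j$-planes. By compactness, the right side of \eqref{eq:UWC} is at least $c|w|$, so part (a) applies. Suppose that $\HH^\ell(\Theta)>0$. Blowing up at a typical point of $\Theta$ gives a measure $w\,\HH^\ell|_\pi$, with $w\ne0$, that is annihilated by $\A$. Then $\A(\xi)w=0$ on $\pi^\perp$, contrary to the assumption.

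Conversely, let $\dim H=j$ and $0\ne w\in\bigcap_{\xi\in H\setminus\{0\}}\im\B(\xi)$. We argue as in \cite[Prop.~3.1]{RS}. There is $v\in W^{k-1,1}_{\rm loc}(H)$ with $\B_Hv=\delta_0w$, such that $D^{k-j}v$ is a $0$-homogeneous map plus a multiple of $\log|\cdot|$. If $0$ were a Lebesgue point of $D^{k-j}v$, this map would be constant, and so $w=0$. Hence $u(x',x'')=v(x')$ lies in $\bv^\B_{\rm loc}(\R^n)$, and $D^{k-j}u$ has no Lebesgue point on the $(n-j)$-plane $H^\perp$.
\end{proof}

\end{document}
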